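\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\TT}{\mathbb T}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\st}{\operatorname{st}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ns}[1]{{}^*\!#1}
\newcommand{\proof}{\noindent{\bf Proof:} }
\newcommand{\qed}{\hfill$\Box$\medskip}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\Large\bf Automorphism Groups\medskip\\ of Hyperbolic Semialgebraic Domains}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}\small\sl
We prove that the group of holomorphic automorphisms of every Kobayashi-hyperbolic semialgebraic domain in $\CC^n$, or in the regular part of an affine variety, has finitely many connected components.
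\end{quotation}

\section{Introduction}

Let $M$ be a connected complex manifold of dimension $n$ and $\Aut(M)$ its group of holomorphic automorphisms. When $M$ is Kobayashi-hyperbolic, $\Aut(M)$ is a Lie group of dimension $d(M)\le n^2+2n$ that acts properly on $M$ \cite{Ka}, \cite{Ko}. Large values of $d(M)$ nearly determine the manifold: the case $d(M)>n^2$ was classified by Isaev and Krantz \cite{IK}, and the case $d(M)=n^2$ by Isaev \cite{I}. Their lists consist of domains given by explicit inequalities and of finite quotients of such domains. Examples in \cite{I} show that descriptions by formulas soon become impossible as $d(M)$ decreases.

Here we go in the opposite direction. We assume that $M$ is given by polynomial inequalities and ask what this implies for $\Aut(M)$. The main issue is the group of components, which $d(M)$ does not see and which for general hyperbolic manifolds can be any countable group \cite{Wi}. By a {\it semialgebraic domain} we mean a connected open subset of the regular part of an irreducible affine variety $X\subset\CC^{n'}$, defined by a finite Boolean combination of real polynomial inequalities. The basic case is $X=\CC^n$.

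The closest earlier results are due to Zaitsev \cite{Z1}, \cite{Z2} (see also \cite{HZ}). He proved that $\Aut(M)$ is a Nash group, and so has finitely many components, for bounded semialgebraic domains in $\CC^n$ whose boundary has a Levi non-degenerate piece, under hypotheses ensuring that automorphisms extend to the boundary. In that situation all automorphisms are algebraic by Webster's theorem \cite{We}. In general they are transcendental, and this method is not available. More recently, a question of Koll\'ar and Pardon \cite{KP} was answered in \cite{O}: a bounded semialgebraic domain with a cocompact discrete group of automorphisms is symmetric. Cocompactness allows one to choose the boundary point at which to rescale, whereas for an arbitrary sequence of automorphisms there is no such choice.

Our result requires no boundedness, pseudoconvexity, boundary regularity or cocompactness.

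\begin{theorem}\label{main}\sl
Let $M$ be a hyperbolic semialgebraic domain. Then $\Aut(M)$ has finitely many connected components.
\end{theorem}

\begin{corollary}\label{cor}\sl
Let $M$ be a hyperbolic semialgebraic domain.

\noindent (i) If $d(M)=0$, then $\Aut(M)$ is finite. If $\Aut(M)$ is non-compact, it contains a closed subgroup isomorphic to $\RR$.

\noindent (ii) Every subgroup of $\Aut(M)$ is virtually solvable or contains a non-abelian free group.

\noindent (iii) If $M$ is a non-singular affine variety, then $\Aut(M)$ is finite.

\noindent (iv) $M$ is not biholomorphic to the Teichm\"uller space of a closed surface of genus at least $2$.
\end{corollary}

The main step is a doubling inequality. For $M\subset\CC^n$ it says that, given a degree $d$, a compact set $K\subset M$ and a ball $U\subset M$, we have
$$
\sup_K|p\circ\gamma|\le C\sup_U|p\circ\gamma|
$$
for all $\gamma\in\Aut(M)$ and all polynomials $p$ of degree at most $d$. In this respect automorphisms behave like algebraic maps of bounded degree.

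In Section \ref{charts} we show that doubling yields polynomial coordinates in which automorphisms do not degenerate. In Section \ref{growth} we show that, when doubling fails, the functions involved look like exponentials along a long curve. In Section \ref{doubling} we close such a curve up to a long holomorphic annulus in $M$, obtain a contradiction, and thus prove the inequality. In Section \ref{discs} we deduce that near an orbit all holomorphic discs can be approximated by algebraic discs of bounded degree. In Section \ref{separation} we separate orbits by semialgebraic sets and prove Theorem \ref{main} and Corollary \ref{cor}. Section \ref{examples} shows that neither hypothesis of the theorem can be dropped.

\section{Algebraic Charts}\label{charts}

From now on $M\subset X$ is a hyperbolic semialgebraic domain of dimension $n\ge1$, $G:=\Aut(M)$, and $k_M$ is the Kobayashi distance, which induces the topology of $M$. We write $\Delta(t,r)$ for discs and $B(\zeta,r)$ for balls, and set $\Delta_r:=\Delta(0,r)$, $\Delta:=\Delta_1$. The space of polynomials on $\CC^n$ of degree at most $d$ is $V_d$. Sequences are indexed by $j$, which is often suppressed, and we pass to subsequences freely. Constants $C$ do not depend on $j$.

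Fix a finite morphism $\pi:X\to\CC^n$. Since $\overline M\setminus M$ is semialgebraic of real dimension less than $2n$, there is a non-zero polynomial $\rho(z,\bar z)$ that vanishes on $\pi(\overline M\setminus M)$ and is such that $\pi$ is an unramified covering over $\{\rho\ne0\}$.

Let $U$ be a connected complex manifold. We call a sequence $W_j$ of finite-dimensional spaces of holomorphic functions on $U$ {\it tame} if, for every compact $K\subset U$ and every non-empty open $U_0\Subset U$, we have $\sup_K|w|\le C\sup_{U_0}|w|$ for all $j$ and all $w\in W_j$. Equivalently, any non-zero $w_j\in W_j$, given for infinitely many $j$, can be multiplied by constants so that a subsequence converges locally uniformly to a non-zero function. Tameness passes to subdomains and can be checked locally. A sequence of holomorphic maps $f_j:U\to\CC^n$ is {\it $d$-tame} if $p\mapsto p\circ f_j$ is injective on $V_d$ and the sequence $V_d\circ f_j$ is tame.

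The following lemma is a form of local uniformization. Its triangular construction is related to the complex cells of \cite{BN}.

\begin{lemma}\label{cell}\sl
For all $n\ge0$, $e\ge1$ there is $d=d(n,e)\ge e$ with the following property. Let $f_j:U\to\CC^n$ be $d$-tame, and let ${\cal P}$ be a finite set of sequences $p=(p_j)$ in $V_e$ for which $p_j\circ f_j$ is uniformly bounded. Then, along a subsequence, there are $t_0\in U$, a ball $Q\subset\CC^n$ centered at $0$, maps $P_j\in(V_d)^n$ and holomorphic maps $s_j:Q\to\CC^n$ such that
$$
s_j(0)=f_j(t_0),\qquad P_j\circ s_j={\rm id},
$$
the maps $P_j\circ f_j$ are locally uniformly bounded on $U$, and $p_j\circ s_j$ is uniformly bounded on $Q$ for every $p\in{\cal P}$.
\end{lemma}

\proof We use induction on $n$. The case $n=0$ is trivial, and we set $d(n,e):=d(n-1,2e^2)$. By tameness we are free to shrink $U$.

Write $z=(z',w)$. Add the polynomial $w$ to ${\cal P}$, then add all $w$-derivatives of its members, and discard zero polynomials. Rescale each $p\in{\cal P}$ so that $p\circ f$ has a non-zero limit; this only strengthens the conclusion. Choose $t_1$ at which no limit vanishes and rescale again so that $p(f(t_1))=1$. Let $h\in{\cal P}$ maximize $|\partial_wp(f(t_1))|$, and put $\varrho:=1/\partial_wh(f(t_1))$. Then $\varrho\,\partial_wh\in{\cal P}$, and each $\varrho\,\partial_wp$ is a member of ${\cal P}$ times a constant of modulus at most $1$.

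Call $z$ {\it $\delta$-good} if $|p(z)-1|\le\delta$ for all $p\in{\cal P}$. Suppose that $z$ is $\delta$-good with $\delta\le1/4$, and let $|v|<1/16$. By Taylor's formula $z_v:=(z',w+\varrho v)$ is $(\delta+4|v|)$-good, and hence $|\partial_vh(z_v)-1|\le1/2$. Therefore the equation
\begin{equation}\label{solve}
h(z_v)=h(z)+\xi,\qquad |\xi|<1/32,
\end{equation}
has a unique solution with $|v|<1/16$, and it satisfies $|v|\le2|\xi|$.

Shrink $U$ about $t_1$ so that all points of $f(U)$ are $1/100$-good. For $p\in{\cal P}$ let $R_p(z',T)$ be the resultant of $h-1$ and $T-p$ with respect to $w$. Let ${\cal P}'$ consist of the leading coefficient of $h$ in $w$ and of the non-zero coefficients of all the $R_p$ in $T$. These are polynomials in $z'$ of degree at most $2e^2$. Rescale them to have non-zero limits along $f$, and shrink $U$ so that the limits are bounded and bounded away from $0$. The induction hypothesis, applied to ${\cal P}'$ and the first $n-1$ components of $f$, gives $t_0$, $Q'$, $P'$, $s'$. After shrinking $Q'$ we have $|q\circ s'/q(s'(0))-1|<\varepsilon$ on $Q'$ for all $q\in{\cal P}'$, with any prescribed $\varepsilon>0$.

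By (\ref{solve}) with $z=f(t_0)$, there is a $1/10$-good point $(s'(0),\tilde w)=z_v$, with $|v|\le 1/50$, at which $h=1$. Continue $\tilde w$ along paths in $Q'$ as a root of $h(s'(x'),w)=1$. For $p\in{\cal P}$ the value $p(s'(x'),\tilde w)$ is a root of $R_p(s'(x'),\cdot)$. Normalize $R_p$ so that the largest coefficient of $R_p(s'(0),\cdot)$ has modulus $1$. On some circle of radius between $1/20$ and $1/10$ about the initial root, $|R_p(s'(0),\cdot)|$ has a positive lower bound depending only on $e$. For small $\varepsilon$ no root crosses this circle. Thus the point $(s'(x'),\tilde w)$ remains $1/5$-good. In particular $\tilde w$ stays bounded and $\partial_wh$ stays away from $0$, so $\tilde w$ extends holomorphically to $Q'$.

For $|x_n|<1/100$ let $s(x',x_n):=(s'(x'),\tilde w(x')+\varrho v)$, where $v$ is found from (\ref{solve}) so that $h\circ s=h(f(t_0))+x_n$. Put $P:=(P',h-h(f(t_0)))$. Then $P\circ s={\rm id}$, all values of $s$ are $1/2$-good, and $s(0)=f(t_0)$ by uniqueness.\qed

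\begin{proposition}\label{chart}\sl
There is $d_0=d_0(M)$ with the following property. Let $\gamma_j\in G$, let $c_j:U\to M$ be holomorphic maps with values in a fixed compact set, and suppose that $f_j:=\pi\gamma_jc_j$ is $d_0$-tame. Then, along a subsequence, there are $t_0\in U$ and $P_j\in(V_{d_0})^n$ such that the maps $P_j\circ f_j$ are locally uniformly bounded and the differentials of $P_j\pi\gamma_j$ at $c_j(t_0)$ have uniformly bounded inverses.
\end{proposition}

\proof Let $e:=\max(1,\deg\rho)$ and $d_0:=d(n,e)$. Choose a basis $p_a$ of $V_e$, depending on $j$, for which the functions $p_a\circ f$ are orthonormal in $L^2$ of a small ball. They converge to linearly independent functions $y_a$. Up to a constant factor, $\rho=\sum r_{ab}\,p_a\overline{p_b}$ with $\max|r_{ab}|=1$, and we may assume $r_{ab}\to r^\infty_{ab}$. The products $y_a\overline{y_b}$ are linearly independent. Hence, after shrinking $U$, the function $\sum r^\infty_{ab}\,y_a\overline{y_b}$ is bounded away from $0$.

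Apply Lemma \ref{cell} to the $p_a$. The functions $p_a\circ s$ are equicontinuous at $0$, so $\rho\circ s$ has no zeros on a smaller ball $Q$ independent of $j$. Thus $s$ lifts to $\tilde s:Q\to X$ with $\tilde s(0)=\gamma c(t_0)$. The image of $\tilde s$ is connected and avoids $\overline M\setminus M$, so it lies in $M$. The map $\gamma^{-1}\tilde s:Q\to M$ is a right inverse of $P\pi\gamma$ and sends $0$ to $c(t_0)$. Its differential at $0$ is bounded because $M$ is hyperbolic.\qed

\section{Functions of Rapid Growth}\label{growth}

This section does not involve $M$. We first record a standard estimate.

\begin{lemma}\label{zeros}\sl
Let $h_j$ be holomorphic on a domain $\Omega\subset\CC^k$, let $L_j\to\infty$, and set $u_j:=L_j^{-1}\log|h_j|$. Suppose that the $u_j$ are locally uniformly bounded above and that their maxima over some compact set are bounded below. Then $(u_j)$ is relatively compact in $W^{1,1}_{\rm loc}$. Moreover, for $\Omega'\Subset\Omega$ and $\eta>0$ there is $C$ such that, for large $j$, we have $u_j\ge-C$ on $B(a,L_j^{-2/3})$ for all $a\in\Omega'$ outside a set of measure less than $\eta$.
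\end{lemma}

\proof The first assertion is contained in Theorems 3.2.12 and 3.2.13 of \cite{Hor}. It shows that the zero set of $h_j$ has locally area $O(L_j)$. By Lelong's inequality its $2L_j^{-2/3}$-neighborhood has locally volume $O(L_j^{-1/3})$. Discard this neighborhood, and also the set where $u_j<-C'$, which is small for large $C'$. At the remaining points apply Harnack's inequality.\qed

The next proof combines a Wronskian estimate in the spirit of \cite{VP} with the rescaling argument of Brody and Zalcman.

\begin{proposition}\label{curve}\sl
Let $W_j$ be $m$-dimensional spaces of functions holomorphic near the closure of the unit ball $B\subset\CC^n$, and suppose that $(W_j)$ is not tame on $B$. Set $A:=12m+8$. Then, along a subsequence, there are numbers $N=N_j\to\infty$, holomorphic maps $c:\Delta_N\to B$ and holomorphic functions $g_1,\dots,g_m$ on $\Delta_N$ with $|g_i|\le2$, such that

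\noindent (i) $w\mapsto w\circ c$ is an isomorphism of $W_j$ onto the space of solutions of
\begin{equation}\label{ode}
(\partial_t-g_m)\cdots(\partial_t-g_1)y=0;
\end{equation}

\noindent (ii) the $g_i$ converge locally uniformly to constants $\lambda_i$, and $\max|\lambda_i|=1$;

\noindent (iii) for $|t|\le N/2$ the ball $B(c(t),N^{-A})$ lies in $B$, and
$$
\sup_{B(c(t),N^{-A})}|w|\le C\sup_{\Delta(t,1)}|w\circ c|\qquad\hbox{for all }w\in W_j.
$$
\end{proposition}

\proof (1) {\it Choice of a ball.} For $\zeta\in B$ set $r(\zeta):=(1-|\zeta|)/100$ and
$$
\ell_j(\zeta):=\max_{w\in W_j\setminus\{0\}}\log\Bigl(\sup_{B(\zeta,2r(\zeta))}|w|\Big/\sup_{B(\zeta,r(\zeta))}|w|\Bigr).
$$
For fixed $j$ the orders of vanishing of elements of $W_j$ on $\overline B$ are bounded, so $\ell_j=O(\log(1/r))$ and $r\ell_j$ is bounded. A bound independent of $j$ would imply tameness, by chains of balls. Hence there are $\zeta_j$ with $r(\zeta_j)\ell_j(\zeta_j)\ge\frac12\sup r\ell_j\to\infty$.

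Put $L:=\ell_j(\zeta_j)$. Then $L\to\infty$, $r(\zeta_j)\ge1/L$, and $\ell_j\le4L$ on $B(\zeta_j,50r(\zeta_j))$. Change coordinates by a translation and a dilation so that $B(\zeta_j,r(\zeta_j))$ becomes $B$. Chains of balls and Lemma \ref{zeros} give, for each fixed $\varepsilon>0$,
\begin{equation}\label{dbl}
\sup_{20B}|w|\le e^{CL}\sup_{\varepsilon B}|w|,\qquad w\in W_j.
\end{equation}
Choose a basis $w_1,\dots,w_m$ of $W_j$, orthonormal in $L^2(B)$, with $\sup_{2B}|w_1|=e^L\sup_B|w_1|$.

\medskip
(2) {\it Wronskians.} For $a=(a_0,\dots,a_m)\in\Omega:=10B\times\CC^{nm}$ let $c_a(t):=\sum a_it^i$, and let $h_i(a)$ be the Wronskian of $w_1\circ c_a,\dots,w_i\circ c_a$ at $t=0$. We claim that Lemma \ref{zeros} applies to each $h_i$. The upper bound follows from (\ref{dbl}).

For the lower bound fix a small $\varepsilon$. By (\ref{dbl}) the Gram determinant of the $w_i$ on $\varepsilon B$ is at least $e^{-CL}$. Hence there are points $\xi_1,\dots,\xi_m\in\varepsilon B$ with $|\det(w_i(\xi_k))|\ge e^{-CL}$. Lagrange interpolation at $m$ fixed points of $\Delta$ gives a curve $c_a$ through the $\xi_k$ with $c_a(\Delta_3)\subset B$. The functions $y_i:=w_i\circ c_a$ then satisfy
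\begin{equation}\label{indep}
\sup_\Delta\Bigl|\sum b_iy_i\Bigr|\ge e^{-CL}|b|,\qquad b\in\CC^m.
\end{equation}
Let $H_i(t)$ be the Wronskian of $y_1,\dots,y_i$, with $H_0:=1$. We show by induction that $|H_i|\ge e^{-CL}$ on some circle $|t|=r_i\in[1,2]$.

Near the circle $|t|=r_{i-1}$ define functions $b_k(t)$ by $y_i^{(s)}=\sum_{k<i}b_ky_k^{(s)}$ for $0\le s\le i-2$. Differentiation shows that $\sum b_k'y_k^{(s)}$ vanishes for $s<i-2$ and equals $H_i/H_{i-1}$ for $s=i-2$. Hence $|b_k'|\le e^{CL}|H_i|$ on the circle. If we freeze the $b_k$ at one point of the circle, we obtain $|y_i-\sum b_ky_k|\le e^{CL}\max|H_i|$ on all of it; for $i=1$ this is trivial. By (\ref{indep}), $\max|H_i|\ge e^{-CL}$ on this circle. Cartan's minimum modulus theorem \cite[Chapter I]{Le} now provides $r_i$. The values of $H_i$ on $\overline\Delta_2$ are values of $h_i$ on a fixed compact subset of $\Omega$, so the claim follows.

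\medskip
(3) {\it Choice of the curve.} The functions $L^{-1}\log|w_1|$ converge in $W^{1,1}_{\rm loc}(10B)$. By the choice of $w_1$ and Hartogs' lemma the limit is not constant. Hence $|dw_1(a_0)a_1|\ge C^{-1}L|w_1(a_0)|$ on a subset of a fixed compact set in $\Omega$ whose measure is bounded below. Choose such an $a$ outside the exceptional sets of Lemma \ref{zeros} for $h_1,\dots,h_m$. Then $|d\log h_i|\le CL^{5/3}$ on $B(a,L^{-2/3}/2)$.

Let $\varrho$ be a small fixed multiple of $L^{-2/3}$. For $|a'-a|\le\varrho$ the Wronskians $H_i$ formed along $c_{a'}$ have no zeros on $\overline\Delta_\varrho$. By the classical factorization of Frobenius, $W_j\circ c_{a'}$ is the solution space there of $(\partial_t-\tilde g_m)\cdots(\partial_t-\tilde g_1)y=0$, where $\tilde g_i:=(\log(H_i/H_{i-1}))'$. We have $|\tilde g_i|\le L^2$, and for $a'=a$ also $|\tilde g_1(0)|\ge L/C$.

Take $a'=a$. Let $t_*$ maximize $(\varrho-|t|)\max_i|\tilde g_i(t)|$, and set $\mu:=\max_i|\tilde g_i(t_*)|\le L^2$. Then $(\varrho-|t_*|)\mu\ge L^{1/3}/C$. Define
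$$
N:=L^{1/4},\qquad c(t):=c_a(t_*+t/\mu),\qquad g_i(t):=\tilde g_i(t_*+t/\mu)/\mu.
$$
Then $|g_i|\le2$ on $\Delta_N$ and (i) holds. Statement (ii) follows from the theorems of Montel and Liouville.

To prove (iii), put $t_1:=t_*+t/\mu$ and $t_2:=t_1-L^{-3}$. Consider the curves $c_{a'}(s)=c_a(s)+b(s-t_2)^m$ with $b\in\CC^n$, $|b|\le1/L$. The functions $w\circ c_{a'}$ and $w\circ c_a$ have the same derivatives of orders $k<m$ at $t_2$. These are at most $CL^{2k}S$, where $S:=\sup_{\Delta(t,1)}|w\circ c|$. The differential equation along $c_{a'}$ therefore gives $|w(c_{a'}(t_1))|\le CS$. The points $c_{a'}(t_1)$ fill a ball of radius $L^{-3m-1}$ about $c(t)$. In the original coordinates its radius is at least $L^{-3m-2}=N^{-A}$.\qed

\section{The Doubling Property}\label{doubling}

\begin{proposition}\label{tame}\sl
For every $d$ and every sequence $\gamma_j\in G$, the sequence $\pi\gamma_j$ is $d$-tame on $M$.
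\end{proposition}

\proof We may assume $d\ge d_0$. Suppose that the sequence is not $d$-tame on a coordinate ball $B$, chosen so that the chart is defined on $3B$. Put $\Phi:=\pi\gamma_j$, apply Proposition \ref{curve} to $W_j:=V_d\circ\Phi$, and set $f:=\Phi\circ c$. Below, (iii) refers to that proposition. We reach a contradiction in six steps.

\medskip
(1) {\it Coordinates.} By (\ref{ode}) the sequence $f$ is $d$-tame on $\Delta$. Proposition \ref{chart} gives $t_*\in\Delta$ and $P=(P_1,\dots,P_n)$, where subscripts now denote components. Let $\lambda$ be one of the $\lambda_i$ of modulus $1$. There are $p\in V_d$ with $p\circ f\to e^{\lambda t}$.

Since $c'(t_*)$ is bounded, $|d(p\circ\Phi)|\ge1/C$ at $c(t_*)$. On the other hand, $|d(P_i\circ\Phi)|\le CN^A$ there by (iii). Thus one of the coefficients of $d(p\circ\Phi)$ in the basis $d(P_i\circ\Phi)$ has modulus at least $N^{-A}/C$. Replace the corresponding $P_i$ by $p$ and renumber. With $J(t):=\det d(P\circ\Phi)(c(t))$, we have arranged that $P\circ f$ is locally uniformly bounded and
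\begin{equation}\label{start}
P_1\circ f\to e^{\lambda t},\qquad |J(t_*)|\ge N^{-A}/C.
\end{equation}

(2) {\it A semialgebraic family.} By generic smoothness and Noetherian induction on the space of parameters, there is an integer $D$ with the following property. For every dominant $P\in(V_d)^n$ there is a non-zero $b\in V_D$ such that $P\pi:X\to\CC^n$ is an unramified covering over $\{b\ne0\}$ with at most $D$ sheets. Fix such a $b$ for each $j$.

Choose $\omega\in\CC^l$ with $\QQ$-linearly independent entries such that each $\lambda_i$ equals $k\cdot\omega$ for some $k\in D!\,\ZZ^l$. Let $\Lambda$ consist of these $k$ and of $0$. For $a=(a_k)\in(\CC^n)^\Lambda$ and $u\in(\CC^*)^l$ set
$$
x(a,u):=\sum_{k\in\Lambda}a_ku^k,\qquad \nu(P,a,u):=\#\{z\in M:P\pi(z)=x(a,u)\}.
$$
Regarded as a function of all $P\in(V_d)^n$, $a$ and $u$, the count $\nu$ takes finitely many values (possibly including $\infty$) and has semialgebraic level sets. Write $u_i=r_ie_i$ with $r_i=e^{\tau_i}$ and $e_i=e^{\sqrt{-1}\theta_i}$, where $\tau\in\RR^l$ and $\theta\in\TT^l:=(\RR/2\pi\ZZ)^l$.

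We use Hardt's theorem \cite[Theorem 9.3.2]{BCR}: a continuous semialgebraic map is trivial over each piece of a finite semialgebraic partition of its target, compatibly with any given finite family of semialgebraic subsets of its source. For each $i$ apply it to the projection of $(P,a,r,e)$ that forgets $e_i$, and to the level sets of $\nu$. Let ${\cal F}$ be a finite set of real polynomials in $(P,a,r,e)$ containing polynomials that define the level sets of $\nu$ and, for each $i$, polynomials independent of $e_i$ that define the $i$th partition.

Let ${\cal F}^+$ consist of ${\cal F}$, the function $b\circ x$, and the first component $x_1$ of $x$. Its members are Laurent polynomials in $r$, with exponents in a finite set $H\subset\ZZ^l$ independent of $j$. We have $(h-h')\cdot\omega\ne0$ for distinct $h,h'\in H$. Hence there is $\kappa>0$ such that, for any union $\Sigma$ of at most $|{\cal F}^+||H|^2$ affine hyperplanes in $\RR^l$ with normals of the form $h-h'$, the set
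\begin{equation}\label{good}
\{z\in\Delta:\ \re(\lambda z)>\kappa,\ \operatorname{dist}(\re(\omega z),\Sigma)>2\kappa\}
\end{equation}
has area greater than $1$.

Now put $R:=\beta\log N$, where the constant $\beta\ge1$ will be specified in step (6). Constants $C$ may from here on depend on $\beta$. It is essential that $\kappa$ and $A$ do not.

\medskip
(3) {\it Exponential sums.} By (\ref{ode}) and (iii), $|P\circ\Phi|\le e^{CR}$ on $B(c(t),N^{-A})$ for $|t|\le3R$. In view of (\ref{start}), Lemma \ref{zeros} applies to $J(Rz)$ on $\Delta_2$ with $L_j=R$. So $|J|\ge e^{-CR}$ on $\Delta(Rz,R^{1/3})$ for all $z\in\Delta$ outside a set $Z_j$ of area less than $1/2$. For $t$ in such a disc we apply the inverse function theorem with these bounds. It gives a constant $C_1$ and a local inverse of $P\circ\Phi$ that depends continuously on $t$, is defined on $B(P(f(t)),e^{-C_1R})$, and takes values in $B(c(t),N^{-A}/2)$.

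Write (\ref{ode}) as a first order system $Y'=({\bf A}+{\bf B}(t))Y$. Here ${\bf A}$ is a bounded constant matrix with eigenvalues $g_i(0)$, and ${\bf B}$ is bounded on $\Delta_N$ with ${\bf B}(0)=0$. Replace ${\bf B}$ by its Taylor polynomial of degree $q$ and iterate the variation of constants formula $q$ times, starting from $e^{t{\bf A}}Y(0)$. The entries of the result are sums of the exponentials $e^{g_i(0)t}$ with polynomial coefficients, of degree bounded independently of $j$. The error on $\Delta_{3R}$ is $O\bigl(e^{CR}(R^2/N)^{q+1}|Y(0)|\bigr)$, with $C$ independent of $q$.

Taking $q$ large and grouping the exponents by their limits, we obtain
\begin{equation}\label{approx}
E(t)=x(a(t),e^{\omega t}),\qquad |E-P\circ f|<e^{-C_1R}\ \hbox{ on }\Delta_{3R}.
\end{equation}
The entries of $a(t)$ are {\it slow}, meaning that they satisfy linear differential equations of fixed order with constant coefficients whose characteristic roots tend to $0$ as $j\to\infty$. By adding a very small constant to $a_0$ we ensure that $b\circ E\not\equiv0$.

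\medskip
(4) {\it Leading terms.} Substitute our $P$ and $a=a(t)$ in $F\in{\cal F}^+$, and write
$$
F=\sum_{h\in H}F_h(t,\theta)e^{h\cdot\tau}.
$$
Sums and products of slow functions are slow. So $F_h$ is a trigonometric polynomial in $\theta$ of bounded degree, whose coefficients are sums of a bounded number of products of a slow function and the conjugate of a slow function. We may assume that each $F_h$ vanishes identically either for all $j$ or for none. We disregard the $F_h$ and $F$ that vanish identically.

Choose $T=T_j\to\infty$ with $T\le R^{1/3}$, growing so slowly that the characteristic roots involved, multiplied by $T$, still tend to $0$. Let $\|F_h\|_{t_0}$ be the maximum of $|F_h|$ over $|t-t_0|\le T$ and $\theta\in\TT^l$. In the variable $s=(t-t_0)/T$, the solution spaces of our equations have bases converging to $1,s,s^2,\dots$. Hence, for any sequence $t_0$, a subsequence of $F_h/\|F_h\|_{t_0}$ converges locally uniformly to a non-zero polynomial function of $s$, $\bar s$, $e_i^{\pm1}$. In particular $\|F_h\|_{t_0}$ changes by a bounded factor when $t_0$ moves by at most $T$, and therefore
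\begin{equation}\label{slow}
\log\|F_h\|_{t_0}=\log\|F_h\|_0+o(R)\qquad\hbox{for }|t_0|\le R.
\end{equation}

For each $F$ let $\alpha_h\in[-\infty,0]$ be the limit of $R^{-1}\log(\|F_h\|_0/\max_{h'}\|F_{h'}\|_0)$. Let $\Sigma$ be the union over all $F$ of the hyperplanes $\alpha_h+h\cdot\xi=\alpha_{h'}+h'\cdot\xi$, where $h\ne h'$ and $\alpha_h,\alpha_{h'}$ are finite. Choose $z_j\notin Z_j$ in the set (\ref{good}), and put
$$
t_0:=Rz_j,\qquad t=t_0+Ts,\qquad {\cal C}:=\{\tau\in\RR^l:|\tau-\re(\omega t_0)|<\kappa R\}.
$$
By (\ref{slow}), for each $F$ a single index $h=h(F)$ dominates on ${\cal C}$. That is,
\begin{equation}\label{lead}
\frac{F}{\|F_h\|_{t_0}e^{h\cdot\tau}}\to F^\infty(s,\theta)\not\equiv0
\end{equation}
uniformly for $|s|\le2$, $\tau\in{\cal C}$, $\theta\in\TT^l$.

Consider $F=x_1$. Normalized slow functions converge on $\Delta$ to polynomials, and distinct exponentials are linearly independent over polynomials. Hence (\ref{start}) and (\ref{approx}) show that the first components of the $a_k(t)$ are bounded on $\Delta$, and that the one with $k\cdot\omega=\lambda$ tends to $1$. By (\ref{slow}), at $\tau=\re(\omega t_0)$ the corresponding term of $x_1$ has size at least $e^{\kappa R-o(R)}$, while the term with $k=0$ has size at most $e^{o(R)}$. So the dominant index $k:=h(x_1)$ is non-zero, and
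\begin{equation}\label{big}
\|(x_1)_k\|_{t_0}\,e^{k\cdot\re(\omega t_0)}\ge e^{\kappa R/2}.
\end{equation}
We renumber the coordinates of $u$ so that $k_1\ne0$.

For $F=x_1$ and $F=b\circ x$, the limit $F^\infty$ is a holomorphic polynomial in $s$ times a character of $\TT^l$. Choose a disc $S\Subset\Delta$ on whose closure neither polynomial vanishes. Regard ${\cal U}:=S\times{\cal C}\times\TT^l$ as a domain in $\CC\times(\CC^*)^l$. For large $j$ the map $(s,u)\mapsto x(a(t),u)$ takes ${\cal U}$ into $\{b\ne0\}$. It factors through $u\mapsto u^{D!}$, so it sends every loop to a $D!$-th power, which acts trivially on the sheets. Hence it lifts, with any initial value, to a holomorphic map
$$
\sigma:{\cal U}\to X,\qquad P\pi\sigma(s,u)=x(a(t),u).
$$
The curve $\Gamma(s):=(s,e^{\omega t})$, $s\in S$, lies in ${\cal U}$. By step (3) there is a continuous map $\tilde c$ with $P\Phi\tilde c(t)=E(t)$ and $|\tilde c(t)-c(t)|<N^{-A}/2$ for $s\in S$. We choose $\sigma$ so that $\sigma(\Gamma(s))=\gamma_j(\tilde c(t))$. In particular, $\sigma$ maps the curve $\Gamma$ into $M$.

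\medskip
(5) {\it Circles in $M$.} Write $\theta=(\theta_1,\theta')$. We claim that there is a non-empty open set $O\Subset S\times\TT^{l-1}$ such that, for large $j$, the map $\sigma$ sends all of
$$
{\cal U}_O:=\{(s,\tau,\theta)\in{\cal U}:(s,\theta')\in O\}
$$
into $M$.

Choose $\zeta\in\CC$ so that the entries of $v:=\im(\omega\zeta)$ are linearly independent over $\QQ$. The flow of $v$ on $\TT^l$ is minimal. As $t$ moves by a bounded real multiple of $\zeta$, the $\theta$-coordinate of $\Gamma$ follows this flow, while $s$ changes by $O(1/T)$. This gives the following property of $\Gamma$.

\smallskip
\noindent $(*)$ Every fixed segment $\{(s,\theta+yv):|y|\le y_0\}$ in $S\times\TT^l$ is, as $j\to\infty$, a uniform limit of projections of arcs of $\Gamma$.
\smallskip

Let $\Pi$ be the product of the $F^\infty$ with $F\in{\cal F}$. It is a non-zero real polynomial function. Choose a connected $O$ such that, over a neighborhood of $\overline O$, the zero set of $\Pi$ is a finite (possibly empty) union of disjoint real-analytic graphs $\theta_1=\eta(s,\theta')$. If $v$ were tangent to an open part of a graph, then for some $s$ the function $\Pi(s,\cdot)$ would vanish on a segment parallel to $v$. It would then vanish on a dense line, hence identically, which is impossible over $O$. So after shrinking $O$ we may assume that $v$ is transversal to all the graphs.

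Let ${\cal B}$ be the closed subset of ${\cal U}_O$ on which $\sigma\notin M$. The function $\nu$ counts the sheets that lie in $M$, and lying in $M$ is an open condition on each sheet. Therefore a connected set on which $\nu$ is constant is either contained in ${\cal B}$ or disjoint from it.

If $F\in{\cal F}$ is independent of $e_1$, then $F^\infty$ has no zeros over $\overline O$. By (\ref{lead}), $O\times{\cal C}$ is thus mapped into a single piece of the first Hardt partition. Consequently the circle bundle ${\cal U}_O\to O\times{\cal C}$ has a continuous trivialization in which ${\cal B}$ is a union of horizontal sections.

By $(*)$ the curve $\Gamma$ meets ${\cal U}_O$, so ${\cal B}\ne{\cal U}_O$. Suppose that ${\cal B}\ne\emptyset$ for infinitely many $j$. Then some horizontal section $\theta_1=\vartheta(s,\theta',\tau)$ lies in the boundary of ${\cal B}$. At its points $\nu$ is not locally constant, so at each of them some $F\in{\cal F}$ that is not identically zero vanishes. By (\ref{lead}) and the connectedness of $O\times{\cal C}$, the function $\vartheta$ converges uniformly to one of the functions $\eta$. Apply $(*)$ to a short segment crossing the graph of $\eta$. Along the corresponding arc of $\Gamma$ the difference $\theta_1-\vartheta$ changes sign. Hence $\Gamma$ meets ${\cal B}$, contrary to step (4). This proves the claim.

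\medskip
(6) {\it The annulus.} Choose $s_1$ with $\Gamma(s_1)=(s_1,u^0)\in{\cal U}_O$, and put $t_1:=t_0+Ts_1$. Let ${\cal A}_r:=\{u_1:|\log|u_1/u_1^0||<r\}$. By step (5) we have a holomorphic map
$$
\psi:{\cal A}_{\kappa R/2}\to M,\qquad \psi(u_1):=\gamma_j^{-1}\sigma(s_1,u_1,u_2^0,\dots,u_l^0),
$$
with $\psi(u_1^0)=\tilde c(t_1)\in B$. For small $\delta$ the diameter of ${\cal A}_{2\delta\kappa R}$ in the Poincar\'e metric of ${\cal A}_{\kappa R/2}$ is $O(\delta)+o(1)$. Since $M$ is hyperbolic, there is $\delta>0$, depending only on $M$ and $B$, such that $\psi({\cal A}_{2\delta\kappa R})\subset2B$ for large $j$. Expanding $\psi$ in a Laurent series, we see that its oscillation on ${\cal A}_{\delta\kappa R}$ is $O(e^{-\delta\kappa R})=O(N^{-\delta\kappa\beta})$.

We fix $\beta$ so that $\delta\kappa\beta>A$. Then $\psi({\cal A}_{\delta\kappa R})\subset B(c(t_1),N^{-A})$. Let $u_1\in{\cal A}_{\delta\kappa R}$ and $u=(u_1,u^0_2,\dots,u^0_l)$. From (iii), (\ref{approx}), (\ref{lead}) and (\ref{big}) we obtain
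$$
|x_1(a(t_1),u)|=|P_1\Phi\psi(u_1)|\le C\sup_{\Delta(t_1,1)}|P_1\circ f|\le C\,|x_1(a(t_1),u^0)|.
$$
But by (\ref{lead}) the ratio $|x_1(a(t_1),u)/x_1(a(t_1),u^0)|$ is comparable to $|u_1/u_1^0|^{k_1}$, whose supremum over ${\cal A}_{\delta\kappa R}$ tends to infinity. This contradiction proves the proposition.\qed

\section{Algebraic Discs}\label{discs}

We say that a holomorphic disc $\Delta\to M$ has {\it complexity at most $q$} if its graph is a semialgebraic set defined by at most $q$ polynomials of degree at most $q$. Such discs form a semialgebraic family. The next proof uses the division trick of Artin and Tougeron (see \cite{A}).

\begin{proposition}\label{nash}\sl
Let $K\subset M$ be compact, $r>1$ and $\varepsilon>0$. There is $q$ with the following property. For every $\gamma\in G$, every holomorphic map $c:\Delta_r\to K$ and every $a\in\Delta$, there is a holomorphic map $\tilde c:\Delta\to M$ such that $\gamma\tilde c$ has complexity at most $q$ and
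$$
\tilde c(0)=c(0),\qquad \tilde c(a)=c(a),\qquad k_M(c,\tilde c)<\varepsilon\ \hbox{ on }\Delta.
$$
\end{proposition}

\proof Suppose that $\gamma_j,c_j,a_j$ violate the statement for $q=j$. We may assume $c_j\to c$ and $a_j\to a$. Apply Propositions \ref{tame} and \ref{chart}, the latter to the inclusion of a small ball in $M$. We obtain $P_j\in(V_{d_0})^n$ such that $\Psi_j:=P_j\pi\gamma_j$ converges on $M$ to a map $\Psi$ whose critical set $Z$ is a proper analytic subset.

Polynomial vector fields tangent to $X$ span the tangent spaces of $M$. Replacing $c_j(t)$ by $\exp(t(t-a_j)v)(c_j(t))$ for a suitable small field $v$ of this kind, we may assume that $c(\Delta)\not\subset Z$. Choose $r'\in(1,r)$ with $c(\partial\Delta_{r'})\cap Z=\emptyset$. Vector bundles over a disc are trivial, so the same flows give charts $y\mapsto\chi(t,y)$ centered at $c(t)$ that depend holomorphically on $t$ near $\overline\Delta_{r'}$. Write $c_j(t)=\chi(t,y_j(t))$ and
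$$
\Psi_j\bigl(\chi(t,y_j(t)+y)\bigr)=x_j(t)+A_j(t)y+O(|y|^2),
$$
with uniform bounds. Let $b_j$ be the monic polynomial whose zeros are those of $\det A_j$ in $\Delta_{r'}$. Its degree is bounded, and $b_jA_j^{-1}$ is holomorphic and uniformly bounded on $\Delta_{r'}$.

Divide $x_j$ by $t(t-a_j)b_j^2$ with remainder, and truncate the Taylor series of the quotient. This gives a polynomial map $\tilde x_j=x_j+b_j^2e_j$ of bounded degree, where $e_j$ vanishes at $0$ and $a_j$ and is as small on $\Delta$ as we please. Under the substitution $y=b_j\cdot(b_jA_j^{-1})z$, the equation $\Psi_j(\chi(t,y_j+y))=\tilde x_j$ becomes, after division by $b_j^2$,
$$
z+O(|z|^2)=e_j(t).
$$
It has a unique small holomorphic solution, which vanishes at $0$ and $a_j$. We obtain a disc $\tilde c_j$ close to $c_j$, with the required values at $0$ and $a_j$, such that $P_j\pi(\gamma_j\tilde c_j)=\tilde x_j$.

The map $\Psi_j$ is locally biholomorphic at some point of $\tilde c_j(\Delta)$. Hence the graph of $\gamma_j\tilde c_j$ lies in a one-dimensional irreducible component of $\{(t,z)\in\CC\times X:P_j\pi(z)=\tilde x_j(t)\}$. This curve has finite fibers over $\CC$, and its degree is bounded by B\'ezout's theorem. The graph of a continuous section of it over $\Delta$ is a union of cells of a cylindrical decomposition adapted to the curve and to $\Delta$. So the complexity of $\gamma_j\tilde c_j$ is bounded, a contradiction.\qed

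\section{Separation of Orbits}\label{separation}

\begin{proposition}\label{sep}\sl
Let $K,K'\subset M$ be compact sets with $GK\cap GK'=\emptyset$. Then there is a semialgebraic subset of $M$ that contains $GK$ and is disjoint from $GK'$.
\end{proposition}

\proof We use an elementary extension $\ns\RR$ of the real line, in the language containing all relations on $\RR$. We take it to be saturated for sets of continuum many conditions. We also require that two points of $(\ns\RR)^k$ lying in the same semialgebraic sets defined over $\RR$ be conjugate under a field automorphism of $\ns\RR$ that fixes $\RR$. Any sufficiently big model in the sense of \cite[Sections 10.1, 10.2]{Hod} has both properties. Points of manifolds, automorphisms and holomorphic discs can be coded by real numbers, so the transfer principle applies to them. We write $\st$ for the standard part.

Suppose that the proposition is false. Then every finite semialgebraic partition of $M$ has a piece that meets both $GK$ and $GK'$. By saturation there are $\gamma,\gamma'\in\ns G$, $x_0\in\ns K$, $x_0'\in\ns K'$ and a field automorphism $\Theta$ fixing $\RR$ such that
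\begin{equation}\label{conj}
\Theta(\gamma'x_0')=\gamma x_0.
\end{equation}
Note that $\Theta$ preserves order, standard parts and $\ns M$. We will show that $\st x_0$ and $\st x_0'$ lie in the same orbit, which is a contradiction.

\medskip
(1) {\it Two copies of $M$.} An {\it algebraic disc} is an internal holomorphic map $\delta:\ns\Delta\to\ns M$ of standard complexity. This class is preserved by $\delta\mapsto\Theta\delta\Theta^{-1}$. Define $\hat k(z,w)\in[0,\infty]$, for $z,w\in\ns M$, as the infimum of the standard parts of the Poincar\'e lengths of finite chains of algebraic discs from $z$ to $w$. It is a $\Theta$-invariant pseudodistance. For $g\in\ns G$ we have
\begin{equation}\label{iso}
\hat k(gx,gy)\ge\st k_M(x,y),
\end{equation}
with equality if $x$ and $y$ are near-standard in $M$. The equality follows by applying Proposition \ref{nash} to the discs of a standard chain from $\st x$ to $\st y$, and to linear discs in charts joining $x$ to $\st x$ and $y$ to $\st y$.

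Let $Y$ be the metric space associated with $\hat k$, and $[z]$ the class of $z$. The maps
$$
\iota(x):=[\gamma x],\qquad \iota'(x):=[\Theta(\gamma'x)]
$$
are isometric embeddings of $(M,k_M)$ in $Y$. If $[z]$ is sufficiently close to $\iota(x)$, then by (\ref{iso}) the point $\gamma^{-1}z$ is near-standard, and $[z]=\iota(\st\gamma^{-1}z)$. So $\iota(M)$ is open, and likewise $\iota'(M)$. The two sets intersect by (\ref{conj}).

For an algebraic disc $\delta$ define a continuous map $\bar\delta:\Delta\to Y$ by $\bar\delta(t):=[\delta(t)]$. Where it is defined, $\iota^{-1}\bar\delta$ is the standard part of the internal holomorphic map $\gamma^{-1}\delta$, and hence is holomorphic. The same holds for $\iota'^{-1}\bar\delta$, with $\gamma'^{-1}\Theta^{-1}\delta\Theta$ in place of $\gamma^{-1}\delta$. By Proposition \ref{nash}, the image under $\iota$ of any small holomorphic disc is a uniform limit of maps $\bar\delta$. Therefore $\iota'^{-1}\iota$ is holomorphic where it is defined, and so is its inverse. Thus $\hat M:=\iota(M)\cup\iota'(M)$ is a complex manifold.

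We identify $M$ with $\iota(M)$ and put $M':=\iota'(M)$. From now on $\hat M$, with its distance, is treated as a standard object, so that $\ns M\subset\ns\hat M$.

\medskip
(2) {\it The copies coincide.} Suppose that $y\in M'$ is a boundary point of $M$ in $\hat M$. Fix a small $r>0$. We first show that
\begin{equation}\label{near}
\st(\gamma^{-1}z)=[z]\ \hbox{ in }\hat M\qquad\hbox{whenever }z\in\ns M,\ \hat k([z],y)\le r.
\end{equation}
Take $x\in M$ close to $y$. Apply Proposition \ref{nash} to $\gamma'$ and a linear disc in a chart at $\iota'^{-1}(y)$, and then apply $\Theta$. This gives an algebraic disc $\delta$ with $\bar\delta(\Delta)\subset M'$, $\bar\delta(0)=x$, and $\delta(a)=z$ for some $|a|\le1/2$.

The internal holomorphic map $\gamma^{-1}\delta:\ns\Delta\to\ns M\subset\ns\hat M$ does not increase distances, and its standard part equals $\bar\delta$ near $0$. Consider the open set of $t\in\Delta$ near which this equality holds. Near a limit point of this set $\gamma^{-1}\delta$ is near-standard in $\hat M$, by equicontinuity, and its standard part is holomorphic there. By the identity theorem the set is closed, so it is all of $\Delta$. This proves (\ref{near}).

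Put $y':=\iota'^{-1}(y)$. For $g\in G$ let $C(g)$ be the closure of the set of points $\delta(a)$, where $\delta$ has complexity at most $q$, $\delta(0)=g(y')$, and $a$ is within Poincar\'e distance $r$ of $0$. By Proposition \ref{nash} we can choose $q$ and $r_0>0$, independent of $g$, so that $g^{-1}C(g)$ contains the $k_M$-ball of radius $r_0$ about $y'$. It is contained in the closed ball of radius $r$. Thus the $C(g)$ are compact subsets of $M$ belonging to one semialgebraic family.

It follows that $C:=\Theta(C(\gamma'))$ is an internal compact subset of $\ns M$. Its points satisfy the hypothesis of (\ref{near}), and its interior contains every $z$ with $\hat k([z],y)<r_0$. Let $V$ be a connected neighborhood of $y$ in $\hat M$ contained in the ball of radius $r_0/2$. By (\ref{near}), the boundary of the internal compact set $\gamma^{-1}C$ is disjoint from $\ns V$. The set itself meets $\ns V$, since it contains every point of $M\cap V$. By transfer it contains $\ns V$. Hence $y\in\ns M$, that is, $y\in M$, which is false.

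As $M'$ is connected, we conclude that $M'\subset M$. By symmetry $M'=M$. So $\iota'^{-1}\iota$ is an automorphism of $M$, and by (\ref{conj}) it takes $\st x_0$ to $\st x_0'$.\qed

\noindent{\bf Proof of Theorem \ref{main}:} Fix $p\in M$. Since the action is proper, the isotropy subgroup $G_p$ is compact and the orbit $Gp\cong G/G_p$ is a closed submanifold. Choose $r>0$ so that the closed $k_M$-ball of radius $4r$ about $p$ is compact and meets only one component of $Gp$. Then the $r$-neighborhoods of distinct components are disjoint. The set
$$
K':=\{x\in M:k_M(x,p)=k_M(x,Gp)=r\}
$$
is compact, and $GK'=\{x:k_M(x,Gp)=r\}$.

By Proposition \ref{sep} there is a semialgebraic set $Z\subset M$ that contains $Gp$ and is disjoint from $GK'$. A component of $Z$ that meets $Gp$ lies in the $r$-neighborhood of $Gp$, and hence meets only one component of $Gp$. Being semialgebraic, $Z$ has finitely many components. Therefore so does $Gp$, and since $G_p$ is compact, so does $G$.\qed

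\noindent{\bf Proof of Corollary \ref{cor}:} Statement (i) holds for every Lie group with finitely many components. Statement (ii) follows from the Tits alternative for linear groups in characteristic zero \cite{T}, since the adjoint representation of the identity component has central kernel.

For (iii), note that every plurisubharmonic function on $M$ that is bounded above is constant. On a Stein manifold with this property every action of $\RR$ by automorphisms extends to a holomorphic action of $\CC$ \cite{F}. By hyperbolicity such an action is trivial, so $d(M)=0$ and (i) applies. Statement (iv) follows from (i), since by Royden's theorem \cite{R} the automorphism group of Teichm\"uller space is infinite and discrete.\qed

\section{Examples}\label{examples}

Automorphisms of hyperbolic semialgebraic domains need not be algebraic. For irrational $\alpha\in(0,1)$ the sector $\{0<\arg z<\alpha\pi\}$ is semialgebraic and has the transcendental automorphism $z\mapsto(z^{1/\alpha}+1)^\alpha$. So Theorem \ref{main} cannot be strengthened to say that the action is Nash, as it is in \cite{Z1}.

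Hyperbolicity cannot be omitted. The monomial automorphisms of $(\CC^*)^2$ act on its first homology as $GL_2(\ZZ)$, and therefore lie in infinitely many components.

Nor can polynomials be replaced by real powers, even for bounded pseudoconvex domains. For $\mu=(3+\sqrt5)/2$ consider the Reinhardt domain
$$
\{(z,w)\in\CC^2:|z|^\mu<|w|<|z|^{1/\mu}\},
$$
which is of the kind used in \cite{CL}. The map $(z,w)\mapsto(w,w^3/z)$ is an automorphism of this domain, and it has infinite order on the first homology. Its iterates violate the doubling inequality. This is the behavior that Section \ref{doubling} rules out for semialgebraic domains.

Our argument uses holomorphic polynomials on the ambient variety. We do not know whether Theorem \ref{main} holds for all hyperbolic semialgebraic open subsets of projective manifolds.

\end{document}
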